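\documentclass[11pt,reqno]{amsproc}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[A short proof of scattering for supercritical wave equations]
{A short proof of scattering for radial supercritical waves with bounded critical norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

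\begin{document}

\begin{abstract}
We study radial solutions of the focusing wave equation with an energy-supercritical odd power.
Camliyurt and Kenig proved that in odd dimensions $d\geq 7$ such a solution is global and scatters
whenever its critical Sobolev norm stays bounded. We give a short proof of their theorem, which applies
without change in every dimension $d\geq 4$. It needs neither profile decompositions nor channels of energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns real-valued radial solutions of the Cauchy problem
\begin{equation}\label{NLW}
\begin{split}
&\partial_t^2u-\Delta u=|u|^{p-1}u \qquad\text{in } I\times\R^d,\\
&\vec u(0)=(u_0,u_1)\in\cH:=\dot H^{s}\times\dot H^{s-1}(\R^d),
\end{split}
\end{equation}
where $\vec u=(u,\partial_tu)$. Our standing assumptions are
\begin{equation}\label{range}
d\geq4,\qquad p\geq3\text{ an odd integer},\qquad a:=\frac{2}{p-1},\qquad s=s_p:=\frac d2-a>1 .
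\end{equation}
In particular $|u|^{p-1}u=u^p$ and $0<a\leq1$. Time translations and dilations act on solutions by
\begin{equation}\label{scaling}
u^{\tau,\rho}(t,x)=\rho^{a}\,u(\tau+\rho t,\rho x),\qquad \tau\in\R,\quad \rho>0,
\end{equation}
and $s$ is the exponent for which the dilations preserve the norm of $\cH$. The condition $s>1$ says that
the equation is energy-supercritical. It rules out only the pair $(d,p)=(4,3)$. We prove the following result.

\begin{Theorem}\label{main}
Assume \eqref{range}. Let $u$ be a radial solution of \eqref{NLW}, let $(T_-,T_+)$ be its maximal interval
of existence, and suppose that for some $A\in(0,\infty)$
\begin{equation}\label{bound}
\sup_{0<t<T_+}\norm{\vec u(t)}_{\cH}\leq A .
\end{equation}
Then $T_+=\infty$, and there is a free wave $u_L$ such that $\norm{\vec u(t)-\vec u_L(t)}_{\cH}\to0$ as $t\to\infty$.
\end{Theorem}

For odd $d\geq7$ this is the main theorem of Camliyurt and Kenig \cite[Theorem~1.1]{CK}, and our purpose is
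to give a simpler proof of it. The parity of $d$ plays no role in the argument. To our knowledge the
even-dimensional cases have not appeared before.

Scattering under an a priori critical bound was first established, for supercritical waves, in the defocusing
case. Kenig and Merle \cite{KM11} treated radial solutions in dimension three. Killip and Visan removed the
symmetry assumption in that dimension \cite{KV11b} and treated radial solutions in higher dimensions for a
range of powers \cite{KV11}. The focusing radial problem was solved in dimension three by Duyckaerts, Kenig,
and Merle \cite{DKM14}, with later refinements in \cite{DR17,DY18}, and in dimension five by Dodson and Lawrie
\cite{DL15}. For examples of supercritical blow-up we refer to Collot \cite{Co18} and Glogi\'c and
Sch\"orkhuber \cite{GS21} in the focusing case, and to Cadiot, Ionescu, and Palasek \cite{CIP26} in the
defocusing case.

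The proofs in \cite{DKM14,DL15,CK} use the concentration compactness/rigidity method of Kenig and Merle
\cite{KM08}. In \cite{CK}, a profile decomposition and a perturbation theory produce a minimal counterexample
whose trajectory is precompact up to scaling. Finite time blow-up of this solution is excluded as in
\cite{DKM16}, and a double Duhamel argument shows that it has finite energy. The exterior energy estimate of
\cite{KLLS15} then controls the solution up to a subspace of dimension $(d-1)/2$. The remaining coefficients
are determined by an induction modeled on \cite{KLLS}, which depends on $d$ modulo $4$. Finally, the solution
is compared with a family of singular stationary solutions.

None of these steps occurs below, and we use no result of \cite{CK}. The estimates that we import are the
Strichartz estimates, the fractional Leibniz rule, Hardy's inequality, and the pointwise decay of smooth free waves.

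\subsection{Overview of the proof of Theorem~\ref{main}}
We regard radial functions as functions on the half-plane
\[
\Pi=\{(t,r):\ t\in\R,\ r>0\},\qquad\text{and we write}\qquad
\Box=\partial_t^2-\partial_r^2-\frac{d-1}{r}\,\partial_r .
\]
A sequence $(t_n,r_n)$ in $\Pi$ \emph{escapes} if $|t_n|+|\log r_n|\to\infty$, that is, if it leaves every compact
subset of $\Pi$.

In Section~\ref{sec:cauchy} we show that $u$ is global and scatters if $r^au(t,r)\to0$ along escaping sequences.
If this fails, the Arzel\`a--Ascoli theorem gives a nonzero limit $U$ of the rescalings $u^{t_n,r_n}$, which solves
the equation on all of $\Pi$. This is done in Section~\ref{sec:compactness}, for finite and infinite $T_+$ at once.

Two observations show that $U=0$. The first, in Section~\ref{sec:decay}, is that the incoming and outgoing radiation
of $u$ are fixed vectors in a Hilbert space, so that their rescalings converge weakly to zero. Hence $U$ is recovered
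by integrating the equation from infinity along characteristics. This formula gains a derivative each time it is used,
and yields
\[
|\partial_t^i\partial_r^jU(t,r)|\leq C_{i,j}\,r^{-a-i-j}\qquad\text{for all } i,j\geq0 .
\]

The second, in Section~\ref{sec:rigidity}, is that \emph{there is no need to improve the decay of $U$, because its
high time derivatives already decay fast enough}. By the Landau--Kolmogorov inequality, $f=\partial_t^dU$ satisfies
the closed inequality
\[
\sup_t|\Box f(t,r)|\leq C\,\sup_t|U(t,r)|^{p-1}\,\sup_t|f(t,r)| .
\]
If $r^aU$ is small for $r\geq1$, Gronwall's inequality in the variable $r$ gives $f=0$. Then $U$ is a bounded polynomial
in $t$, so it is stationary, and a single integration (Section~\ref{sec:stationary}) shows that it vanishes.
The general case is reduced to this one by rescaling $U$ around well chosen points.

Several of these ideas have precedents. Combining a weak blow-up limit with unique continuation is the strategy of
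Escauriaza, Seregin, and \v Sver\'ak \cite{ESS03} for the Navier--Stokes equations. Liouville theorems for asymptotic
objects with additional smoothness and decay were used in dispersive problems by Martel and Merle \cite{MM00}.
Radiation fields go back to Friedlander \cite{F62}, and integration along the characteristics of the equation for $ru$
is central to the three-dimensional arguments in \cite{KM11,DKM14}. The closest work to Section~\ref{sec:decay} is that of
Collot, Duyckaerts, Kenig, and Merle \cite{CDKM}. They classify small non-radiative solutions outside a light cone,
prove a gain of one derivative for them in even dimensions, and note that their analysis adapts to supercritical odd
powers. Lemma~\ref{inward} is a form of the classical sideways estimate for one-dimensional waves. We use it as an
elementary radial substitute for uniqueness theorems at infinity, such as those of Kato \cite{K59} and of Alexakis and
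Shao \cite{AS15}. Alexakis and Schlue \cite{AS18} deduced stationarity from unique continuation at infinity in general
relativity. The choice of points in our last step is a variant of the doubling argument of Pol\'a\v cik, Quittner, and
Souplet \cite{PQS07}. We have not seen elsewhere the use of one high time derivative together with the
Landau--Kolmogorov inequality.

Implicit constants may always depend on $d$ and $p$.

\section{The Cauchy problem}\label{sec:cauchy}

\subsection{Strichartz estimates and local well-posedness}
Let $D=\sqrt{-\Delta}$, and let $\mathcal S(t)$ be the free wave group, which is unitary on $\cH$.

\begin{Lemma}[Strichartz estimates, \cite{GV95,KT98}]\label{strichartz}
Let $2\leq q,\ell<\infty$ satisfy $\frac1q+\frac{d-1}{2\ell}\leq\frac{d-1}{4}$, and put $\gamma=\frac d2-\frac1q-\frac d\ell$.
If $\partial_t^2w-\Delta w=h$ on $J\times\R^d$, where $J$ is an interval containing $t_0$, then
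\[
\norm{\vec w}_{L^\infty(J;\cH)}+\norm{D^{s-\gamma}w}_{L^q(J;L^\ell)}
\les\norm{\vec w(t_0)}_{\cH}+\norm{h}_{L^1(J;\dot H^{s-1})}.
\]
\end{Lemma}

The lemma controls the following three norms, for which $\gamma=s$, $s$, and $1$ respectively:
\[
\norm{w}_{S(J)}=\norm{w}_{L^{\frac4a}(J;L^{\frac{4d}{3a}})},\qquad
\norm{w}_{Y(J)}=\norm{w}_{L^{\frac3a}(J;L^{\frac{3d}{2a}})},\qquad
\norm{w}_{W(J)}=\norm{D^{s-1}w}_{L^{2}(J;L^{\frac{2d}{d-3}})}.
\]
The fractional Leibniz rule \cite{GO14} states that
\[
\norm{D^\alpha(fg)}_{L^\ell}\les\norm{D^\alpha f}_{L^{\ell_1}}\norm{g}_{L^{\ell_2}}+\norm{f}_{L^{\ell_3}}\norm{D^\alpha g}_{L^{\ell_4}}
\]
when $\alpha>0$, all exponents lie in $(1,\infty)$, and
$\frac1\ell=\frac1{\ell_1}+\frac1{\ell_2}=\frac1{\ell_3}+\frac1{\ell_4}$. We iterate it and apply H\"older's inequality.
Since $(p-1)a=2$, the result is
\begin{equation}\label{product}
\norm{w_1\cdots w_p}_{L^1(J;\dot H^{s-1})}\les\sum_{i=1}^p\norm{w_i}_{W(J)}\prod_{j\neq i}\norm{w_j}_{S(J)} .
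\end{equation}

A \emph{solution} of \eqref{NLW} on $I$ is a function with $\vec u\in C(I;\cH)$ that belongs to $S(J)\cap W(J)$ for
compact $J\subset I$ and satisfies Duhamel's formula. The free evolution of any data in $\cH$ is small in $S(J)\cap W(J)$
when $J$ is short. By Lemma~\ref{strichartz} and \eqref{product}, the Duhamel map is then a contraction on a small ball
of that space. This gives local existence and uniqueness, and hence the maximal interval $(T_-,T_+)$. In \cite{CK} the
space $W$ is replaced by its Besov analogue. The solutions are the same, because in both cases
$u^p\in L^1_{\rm loc}(I;\dot H^{s-1})$, and the Strichartz estimates hold in both scales of spaces \cite{GV95}.

\subsection{Radial estimates}
The following standard fact is proved in the appendix.

\begin{Lemma}\label{radial}
Let $0\leq\alpha<d/2$ and $\chi\in C_c^\infty(0,\infty)$. Every radial $f\in\dot H^\alpha(\R^d)$, viewed as a function of $r$, satisfies
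$\norm{\chi f}_{H^\alpha(\R)}\leq C(\chi,\alpha)\norm{f}_{\dot H^\alpha(\R^d)}$.
\end{Lemma}

For radial $(f,g)\in\cH$ we have
\begin{align}
\sup_{r>0}r^a|f(r)|&\les\norm{(f,g)}_{\cH},\label{pointwise}\\
\int_0^\infty\Big(|r^af(r)|^2+|r^{a+1}g(r)|^2\Big)\frac{dr}{r}&\les\norm{(f,g)}_{\cH}^2.\label{hardy}
\end{align}
Indeed, the bound \eqref{pointwise} at $r=1$ follows from Lemma~\ref{radial} and the Sobolev embedding on $\R$, and scaling
gives it for all $r$. The bound \eqref{hardy} is Hardy's inequality
$\norm{|x|^{-\alpha}f}_{L^2}\les\norm{f}_{\dot H^\alpha}$, valid for $0\leq\alpha<d/2$ \cite[Chapter~2]{BCD11}, with $\alpha=s$ and $\alpha=s-1$.

\begin{Lemma}\label{free}
If $w$ is a radial free wave with data in $\cH$, then $r^aw(t,r)\to0$ along escaping sequences.
\end{Lemma}

\begin{proof}
By \eqref{pointwise} and density, we may assume that the Fourier transforms of the data lie in
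$C_c^\infty(\R^d\setminus\{0\})$. Stationary phase then gives $|w(t,r)|\leq C(1+|t|+r)^{-(d-1)/2}$, which suffices because $0<a<(d-1)/2$.
\end{proof}

\subsection{A scattering criterion}

\begin{Proposition}\label{criterion}
Let $u$ be a radial solution satisfying \eqref{bound}. Suppose that for every $\epsilon>0$ the set
\[
E_\epsilon=\{(t,r)\in\Pi:\ 0\leq t<T_+,\ r^a|u(t,r)|\geq\epsilon\}
\]
is contained in a compact subset of $\Pi$. Then the conclusions of Theorem~\ref{main} hold.
\end{Proposition}

\begin{proof}
Let $\eta>0$. Split $u=u'+u''$, where $u'=\one_{E_\epsilon}u$. Since $d/a>2$, \eqref{hardy} gives
\[
\norm{u''(t)}_{L^{d/a}}^{d/a}=c\int_0^\infty|r^au''(t,r)|^{d/a}\,\frac{dr}r\les\epsilon^{\frac da-2}A^2 .
\]
Fix $\epsilon$ so that $\norm{u''(t)}_{L^{d/a}}\leq\eta^4$ on $[0,T_+)$. By the hypothesis and \eqref{pointwise}, $u'$ is bounded
and has bounded support, so it belongs to $S([0,T_+))$. Choose $t_0\in[0,T_+)$ with $\norm{u'}_{S([t_0,T_+))}\leq\eta$.
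For $t_0\leq t<T_+$ put $J=[t_0,t]$ and $X(t)=\norm{u}_{Y(J)}+\norm{u}_{W(J)}$. H\"older's inequality yields
\[
\norm{u}_{S(J)}\leq\eta+\norm{u''}_{L^\infty(J;L^{d/a})}^{1/4}\norm{u''}_{Y(J)}^{3/4}\leq\eta\big(1+X(t)^{3/4}\big).
\]
By Lemma~\ref{strichartz} and \eqref{product}, $X(t)$ is finite and
\[
X(t)\leq C_0A+C_0\,\eta^{p-1}\big(1+X(t)^{3/4}\big)^{p-1}X(t).
\]
If $\eta$ is small in terms of $A$, this excludes the value $X(t)=2C_0A$. As $X$ is continuous and $X(t_0)=0$, we get
$X\leq2C_0A$ on $[t_0,T_+)$.

It now follows from \eqref{product} that $u^p\in L^1([t_0,T_+);\dot H^{s-1})$. By Duhamel's formula,
$\mathcal S(-t)\vec u(t)$ converges in $\cH$ as $t\to T_+$. If $T_+$ were finite, $\vec u(t)$ would converge and local existence
would extend $u$ beyond $T_+$. Hence $T_+=\infty$ and $u$ scatters.
\end{proof}

\section{Compactness procedure}\label{sec:compactness}

In this section and the next, $u$ is a radial solution satisfying \eqref{bound}, and $I=[0,T_+)$.

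\subsection{Existence of limiting solutions}
We first extend $u|_I$ to all times by free waves. For $t<0$ we redefine $\vec u(t)=\mathcal S(t)\vec u(0)$.
Suppose that $T_+<\infty$. By \eqref{pointwise} we have $|u|^p\les A^p|x|^{-a-2}$, which is locally integrable in $\R^d$.
The equation therefore shows that $\langle u(t),\phi\rangle$ and $\langle\partial_tu(t),\phi\rangle$ are Lipschitz on $I$ for
each $\phi\in C_c^\infty(\R^d)$. Thus $\vec u(t)$ has a weak limit $\vec u(T_+)$ in $\cH$ as $t\to T_+$, and we set
$\vec u(t)=\mathcal S(t-T_+)\vec u(T_+)$ for $t\geq T_+$. In all cases, the extension $\vec u:\R\to\cH$ is radial and weakly continuous, and
\begin{equation}\label{extended}
\sup_{t\in\R}\norm{\vec u(t)}_{\cH}\leq A,\qquad \Box u=\one_I(t)\,u^p\quad\text{in }\cD'(\Pi).
\end{equation}

\begin{Lemma}\label{limit}
Let $(t_n,r_n)$ be an escaping sequence, and put $u_n=u^{t_n,r_n}$ and $I_n=(I-t_n)/r_n$. Along a subsequence,
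\begin{equation}\label{convergence}
u_n\to U\quad\text{and}\quad\one_{I_n}u_n^p\to U^p\qquad\text{locally uniformly in }\Pi,
\end{equation}
where $U$ is continuous and $\Box U=U^p$ in $\cD'(\Pi)$.
\end{Lemma}

We call such a function $U$ a \emph{limiting solution}.

\begin{proof}
Let $K\subset(0,\infty)$ be a compact interval. Since $s\geq1$, Lemma~\ref{radial} bounds $u_n(t)$ in $H^1(K)$ and
$\partial_tu_n(t)$ in $L^2(K)$, uniformly in $n$ and $t$. In view of the inequality
$\norm{f}_{L^\infty(K)}^2\leq C_K\norm{f}_{L^2(K)}\norm{f}_{H^1(K)}$, the sequence $u_n$ is bounded in $C^{1/2}(\R\times K)$.
The Arzel\`a--Ascoli theorem gives the first limit.

The points $(t_n+r_nt,r_nr)$ escape, uniformly for $(t,r)$ in a compact subset of $\Pi$. At times outside $I$, the function $u$
agrees with one of at most two fixed free waves. Lemma~\ref{free} thus shows that $(1-\one_{I_n})u_n\to0$ locally uniformly.
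This gives the second limit, and we may pass to the limit in $\Box u_n=\one_{I_n}u_n^p$.
\end{proof}

\subsection{The decay property}

\begin{Definition}\label{def:decay}
A solution $U\in C^\infty(\Pi)$ of $\Box U=U^p$ has the \emph{decay property} if there are constants $C_{i,j}$ and $B$ such that
\begin{align}
|\partial_t^i\partial_r^jU(t,r)|&\leq C_{i,j}\,r^{-a-i-j}&&\text{for all }(t,r)\in\Pi\text{ and }i,j\geq0,\label{D1}\\
\int_0^\infty\Big(|r^aU(t,r)|^2+|r^{a+1}\partial_tU(t,r)|^2\Big)\frac{dr}r&\leq B&&\text{for all }t\in\R.\label{D2}
\end{align}
\end{Definition}

\begin{Remark}\label{basic}
Let $U$ have the decay property. We shall use two immediate consequences.
\begin{itemize}
\item[(i)] For fixed $t$, the functions $r^aU$ and $r^{a+1}\partial_tU$ are Lipschitz and square integrable in the variable
$\log r$. Hence they tend to zero as $r\to0$ and as $r\to\infty$.
\item[(ii)] Every rescaling $U^{\tau,\rho}$ satisfies \eqref{D1}--\eqref{D2} with the same constants. Any sequence of rescalings
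therefore has a subsequence converging in $C^\infty_{\rm loc}(\Pi)$. By Fatou's lemma, the limit again has the decay property.
\end{itemize}
\end{Remark}

The rest of the paper is devoted to the following two statements.

\begin{Proposition}\label{decay}
Every limiting solution is smooth in $\Pi$ and has the decay property.
\end{Proposition}

\begin{Proposition}\label{rigidity}
A solution with the decay property vanishes identically.
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Propositions~\ref{decay} and~\ref{rigidity}]
If the conclusion fails, Proposition~\ref{criterion} provides $\epsilon>0$ and an escaping sequence with
$r_n^a|u(t_n,r_n)|\geq\epsilon$. Lemma~\ref{limit} gives a limiting solution with $|U(0,1)|\geq\epsilon$.
This contradicts the two propositions.
\end{proof}

\section{Decay results for limiting solutions}\label{sec:decay}

In this section we prove Proposition~\ref{decay}. Set
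\[
\nu=\frac{d-1}2,\qquad k=\lfloor s\rfloor\geq1,\qquad\beta=k+1-s\in(0,1],
\]
and note that $\nu-a=s-\frac12$. For a time interval $J$, the equation $\Box w=\one_Jw^p$ on $\Pi$ is equivalent to
\begin{equation}\label{oneD}
(\partial_t^2-\partial_r^2)(r^\nu w)=N_J[w]:=r^\nu\Big(\one_J(t)\,w^p-\frac{\nu(\nu-1)}{r^2}\,w\Big).
\end{equation}
We treat the whole right-hand side as a source term, which is why the parity of $d$ is irrelevant. We measure the regularity of
a continuous function $w$ on $\Pi$ by
\[
[w]_j=\sup_{(\tau,\rho)\in\Pi}\norm{w^{\tau,\rho}(0,\cdot)}_{H^j(1,2)} .
\]
This quantity is invariant under \eqref{scaling} and lower semicontinuous under locally uniform convergence.
By Lemma~\ref{radial} and \eqref{extended}, the functions in Lemma~\ref{limit} satisfy
\begin{equation}\label{start}
[U]_k\leq[u_n]_k=[u]_k\les A .
\end{equation}

For a function $G$ on $\Pi$, consider the integral over the two characteristics that join $(t,r)$ to $r=\infty$,
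\[
\cT G(t,r)=\int_{\R}G(t+\sigma,r+|\sigma|)\,d\sigma,
\]
and let $\cT_LG$ be the same integral restricted to $|\sigma|\leq L$. The first lemma shows that the integral converges for
the source term in \eqref{oneD}, once that term has been differentiated at least $k$ times.

\begin{Lemma}\label{source}
Let $j\geq k$ be an integer, let $[w]_j\leq B$, and put $G=\partial_r^jN_J[w]$. For all $t\in\R$, $R>0$, and $L\geq0$,
\begin{equation}\label{tail}
\int_{|\sigma|\geq L}\norm{G(t+\sigma,\cdot+|\sigma|)}_{L^2((R,\infty),\,dr)}\,d\sigma\leq C(j,B)\,(R+L)^{s-j-1}.
\end{equation}
\end{Lemma}

\begin{proof}
With $\tilde w=w^{t,R}(0,\cdot)$ we have
\[
N_J[w](t,Rr)=R^{s-\frac52}\,r^\nu\big(\one_J(t)\,\tilde w(r)^p-\nu(\nu-1)r^{-2}\tilde w(r)\big).
\]
Since $j\geq1$, the space $H^j(1,2)$ is an algebra, and so the norm of this function in $H^j(1,2)$ is at most $C(j,B)R^{s-5/2}$.
Changing variables, we get $\norm{G(t)}_{L^2(R,2R)}\leq C(j,B)R^{s-j-2}$. The exponent satisfies $s-j-2\leq-1-\beta<-1$.
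Summing over dyadic intervals gives the same bound in $L^2(R,\infty)$. The integrand in \eqref{tail} is therefore at most
$C(j,B)(R+|\sigma|)^{s-j-2}$, and we integrate in $\sigma$.
\end{proof}

Next we isolate the radiation of $u$. Recall that $\dot H^{-\beta}(\R)$ is a Hilbert space continuously embedded in the
tempered distributions, and that the functions with Fourier transform in $C_c^\infty(\R\setminus\{0\})$ are dense in it.

\begin{Lemma}\label{radiation}
There exist $g_+,g_-\in\dot H^{-\beta}(\R)$ such that, in $\cD'(\Pi)$,
\begin{equation}\label{rep-u}
2\,\partial_r^{k+1}(r^\nu u)=g_+(r+t)-g_-(r-t)+\cT\partial_r^kN_I[u].
\end{equation}
\end{Lemma}

\begin{proof}
Put $z_\pm=(\partial_t\pm\partial_r)(r^\nu u)$, $Z_\pm=\partial_r^kz_\pm$, and $G=\partial_r^kN_I[u]$. By \eqref{extended} and \eqref{oneD},
$(\partial_t\mp\partial_r)Z_\pm=G$. Moreover, $Z_\pm$ is continuous in $t$ with values in $\cD'(0,\infty)$. Integrating along characteristics,
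we obtain for every $t\in\R$ and $\Lambda>0$
\begin{equation}\label{transport}
Z_\pm(t,r)=Z_\pm(t\mp\Lambda,r+\Lambda)\pm\int_0^\Lambda G(t\mp\sigma,r+\sigma)\,d\sigma\qquad\text{in }\cD'(0,\infty).
\end{equation}

Fix $\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $[\frac12,2]$. We apply Lemma~\ref{radial} to the data of $u^{t,L}$ at time zero, with
the cut-offs $r^\nu\chi$ and $r^\nu\chi'$. This gives
\[
\big\lVert\chi(r)\,L^{\frac32-s}z_\pm(t,Lr)\big\rVert_{H^{s-1}(\R)}\les A\qquad\text{for all }t\in\R,\ L>0 .
\]
The dilation $f\mapsto L^{3/2-s}f(L\,\cdot)$ preserves the $\dot H^{s-1}(\R)$ norm, and $s-1-k=-\beta$. Hence the distributions
\[
g_{\pm,L}(y)=\partial_y^k\big[\chi(1+y/L)\,z_\pm(\mp L,L+y)\big]
\]
are bounded in $\dot H^{-\beta}(\R)$. Let $g_\pm$ be their weak limits along a sequence $L_m\to\infty$.
For $|y|<L/2$ we have $g_{\pm,L}(y)=Z_\pm(\mp L,L+y)$. We take $\Lambda=L_m\pm t$ in \eqref{transport} and let $m\to\infty$,
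using \eqref{start} and Lemma~\ref{source} for the integral. We find
\[
Z_\pm(t,r)=g_\pm(r\pm t)\pm\int_0^\infty G(t\mp\sigma,r+\sigma)\,d\sigma .
\]
The difference of these two identities is \eqref{rep-u}.
\end{proof}

The radiation disappears in the limit.

\begin{Lemma}\label{noradiation}
Every limiting solution satisfies, in $\cD'(\Pi)$,
\begin{equation}\label{rep-U}
2\,\partial_r^{k+1}(r^\nu U)=\cT\partial_r^kN_{\R}[U].
\end{equation}
\end{Lemma}

\begin{proof}
In the notation of Lemma~\ref{limit}, rescaling \eqref{rep-u} gives
\[
2\,\partial_r^{k+1}(r^\nu u_n)=g^n_+(r+t)-g^n_-(r-t)+\cT\partial_r^kN_{I_n}[u_n],\qquad
g_\pm^n(y)=r_n^{\beta+\frac12}g_\pm(r_ny\pm t_n).
\]
We claim that $\langle g_\pm^n,\phi\rangle_{\dot H^{-\beta}}\to0$ for each $\phi\in\dot H^{-\beta}(\R)$. The maps $g_\pm\mapsto g^n_\pm$ are
isometries of this space, so we may assume that $\hat g_\pm,\hat\phi\in C_c^\infty(\R\setminus\{0\})$. The inner product then vanishes
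when $|\log r_n|$ is large. When $|\log r_n|$ stays bounded we have $|t_n|\to\infty$, and an integration by parts in frequency shows that it is
$O(|t_n|^{-1})$. This proves the claim, and it follows that $g_\pm^n(r\pm t)\to0$ in $\cD'(\Pi)$.

By \eqref{convergence}, $N_{I_n}[u_n]\to N_\R[U]$ locally uniformly. Since $\cT_L$ commutes with $\partial_r$, for each fixed $L$ we have
$\cT_L\partial_r^kN_{I_n}[u_n]\to\cT_L\partial_r^kN_\R[U]$ in $\cD'(\Pi)$. By \eqref{start} and \eqref{tail}, the contribution of $\cT-\cT_L$ is
$O(L^{-\beta})$ in $L^\infty_tL^2_r$, both for $U$ and, uniformly in $n$, for $u_n$. Letting $n\to\infty$ and then $L\to\infty$ proves \eqref{rep-U}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{decay}]
We show by induction that $[U]_j<\infty$ for all $j\geq k$. The case $j=k$ is \eqref{start}. Suppose that $[U]_j<\infty$.
By \eqref{tail}, $\cT_L\partial_r^jN_\R[U]$ converges in $\cD'(\Pi)$ as $L\to\infty$. We may therefore differentiate \eqref{rep-U} under the integral
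$j-k$ times:
\[
2\,\partial_r^{j+1}(r^\nu U)=\cT\partial_r^jN_\R[U].
\]
Using \eqref{tail} with $L=0$, we obtain
\[
\big\lVert\partial_r^{j+1}\big(r^\nu U^{t,R}(0,\cdot)\big)\big\rVert_{L^2(1,2)}
=R^{j+1-s}\,\big\lVert\partial_r^{j+1}\big(r^\nu U(t,\cdot)\big)\big\rVert_{L^2(R,2R)}\leq C_j .
\]
For each $R>0$ this holds for almost every $t$, and then for every $t$ because $U$ is continuous.
Together with $[U]_j<\infty$, it gives $[U]_{j+1}<\infty$.

The Sobolev embedding on $(1,2)$ now yields \eqref{D1} for $i=0$ and all $j$. By interpolation, each $\partial_r^jU$ is continuous on $\Pi$.
Since $ap=a+2$, the equation
\[
\partial_t^2U=\partial_r^2U+\frac{d-1}r\,\partial_rU+U^p
\]
gives \eqref{D1} for $i=2$. The case $i=1$ follows from the cases $i=0$ and $i=2$ by Lemma~\ref{LK}, applied to $t\mapsto\partial_r^jU(t,r)$.
Differentiating the equation, we get the remaining cases by induction on $i$. In particular $U\in C^\infty(\Pi)$.

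Finally, by \eqref{hardy} each $u_n$ satisfies \eqref{D2} with $B=CA^2$. We average this inequality over a bounded time interval and use
the weak lower semicontinuity of the $L^2$ norm. As the interval is arbitrary, $U$ satisfies \eqref{D2} for almost every $t$.
Fatou's lemma extends this to every $t$.
\end{proof}

\section{Stationary solutions}\label{sec:stationary}

The stationary case of Proposition~\ref{rigidity} follows from the classical Emden--Fowler change of variables.

\begin{Lemma}\label{stationary}
If $U$ has the decay property and does not depend on $t$, then $U=0$.
\end{Lemma}

\begin{proof}
The function $z(y)=e^{ay}U(e^y)$ solves
\[
z''+2(s-1)z'-a(d-2-a)z+z^p=0,\qquad y\in\R .
\]
By Remark~\ref{basic}(i), $z\to0$ as $y\to\pm\infty$. By \eqref{D1}, $z''$ is bounded, so that $z'\to0$ as well.
Multiplying the equation by $z'$ and integrating gives $(s-1)\int_\R(z')^2\,dy=0$. Since $s\neq1$, $z$ is constant, and hence zero.
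\end{proof}

This is the step at which the argument fails, as it must, for the energy-critical equation.

\section{Rigidity argument}\label{sec:rigidity}

We now prove Proposition~\ref{rigidity}, in three steps. The first two rest on an estimate in which $r$ is the evolution variable.
Given $b\in(0,\infty]$ and $f\in C^2(\Pi)$, we write
\[
\norm{f}_r=\sup_{|t|<r+b}|f(t,r)|,\qquad
M_f(r)=\max\Big\{\frac{\norm{f}_r}{r},\ \norm{\partial_tf+\partial_rf}_r,\ \norm{\partial_tf-\partial_rf}_r\Big\}.
\]
When $b=\infty$, the supremum is over all $t\in\R$.

\begin{Lemma}\label{inward}
Let $0<R_1<R_2$ and $K\geq0$. Suppose that $M_f$ is bounded on $[R_1,R_2]$, and that
$\norm{\Box f}_r\leq Kr^{-2}\norm{f}_r$ for all $r\in[R_1,R_2]$. Then
\[
M_f(R_1)\leq(R_2/R_1)^{d+K}\,M_f(R_2).
\]
\end{Lemma}

\begin{proof}
We have
\[
(\partial_t\mp\partial_r)(\partial_tf\pm\partial_rf)=\Box f+\frac{d-1}{r}\,\partial_rf,\qquad
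\partial_r\Big(\frac fr\Big)=\frac{\partial_rf}{r}-\frac f{r^2}.
\]
For $|t|<r+b$ and $R_1\leq r\leq R_2$, the right-hand sides are at most $(d+K)M_f(r)/r$ in absolute value.
We integrate these identities along the segments $(t\mp\sigma,r+\sigma)$ and $(t,r+\sigma)$ respectively, where $0\leq\sigma\leq R_2-r$.
If $(t,r)$ lies in the region $\{|t|<r+b\}$, so do all three segments. Therefore
\[
M_f(r)\leq M_f(R_2)+(d+K)\int_r^{R_2}M_f(\rho)\,\frac{d\rho}{\rho},\qquad R_1\leq r\leq R_2,
\]
and Gronwall's inequality completes the proof.
\end{proof}

\subsection{Step 1: solutions with vanishing data}
No condition of regularity is imposed at $r=0$, so a solution with zero data could a priori emerge from the vertex of the light cone.
We first rule this out.

\begin{Lemma}\label{zerodata}
If $U$ has the decay property and $U(0,\cdot)=\partial_tU(0,\cdot)=0$, then $U=0$.
\end{Lemma}

\begin{proof}
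By \eqref{oneD}, $r^\nu U$ solves a linear one-dimensional wave equation with a potential that is smooth in $\Pi$.
Finite speed of propagation gives $U=0$ for $|t|<r$. Hence all derivatives of $U$ vanish for $|t|\leq r$.

Fix a finite $b>0$. We apply Taylor's formula in $t$, based at $t=\pm r$, to $U$ and its first derivatives. By \eqref{D1},
\[
M_U(r)\leq C_m\,b^m\,r^{-a-1-m}\qquad\text{for every integer }m\geq1 .
\]
Moreover $|\Box U|=|U|^p\leq Kr^{-2}|U|$, with $K=C_{0,0}^{p-1}$. Choosing $m\geq d+K$ and letting $R_2\to\infty$ in Lemma~\ref{inward},
we get $M_U(R_1)=0$ for every $R_1>0$. Since $b$ is arbitrary, $U=0$.
\end{proof}

\subsection{Step 2: solutions that are small outside a cylinder}

\begin{Lemma}\label{cylinder}
There is $\epsilon_0=\epsilon_0(d,p)>0$ with the following property. If $U$ has the decay property and
\begin{equation}\label{small}
r^a|U(t,r)|\leq\epsilon_0\qquad\text{for all }t\in\R\text{ and }r\geq1,
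\end{equation}
then $U=0$.
\end{Lemma}

\begin{proof}
Take $b=\infty$ and $f=\partial_t^dU$. By Lemma~\ref{LK}, applied to $t\mapsto U(t,r)$,
\[
\norm{\partial_t^iU}_r\les\norm{U}_r^{1-i/d}\,\norm{f}_r^{i/d},\qquad0\leq i\leq d .
\]
Now $\Box f=\partial_t^d(U^p)$ is a sum of $p^d$ products $\partial_t^{i_1}U\cdots\partial_t^{i_p}U$ with $i_1+\dots+i_p=d$. Consequently
\begin{equation}\label{closed}
\norm{\Box f}_r\leq C_*\norm{U}_r^{p-1}\norm{f}_r\qquad\text{for all }r>0,
\end{equation}
where $C_*$ depends only on $d$ and $p$. Define $\epsilon_0$ by $C_*\epsilon_0^{p-1}=1$.

By \eqref{D1}, $M_f(r)\leq Cr^{-a-d-1}$. By \eqref{small} and \eqref{closed}, Lemma~\ref{inward} applies on $[1,R]$ with $K=1$. Thus, for $1\leq r<R$,
\[
M_f(r)\leq R^{d+1}M_f(R)\leq CR^{-a}.
\]
Letting $R\to\infty$ gives $M_f(r)=0$ for $r\geq1$. For $r<1$ we apply Lemma~\ref{inward} on $[r,1]$ with $K=C_*C_{0,0}^{p-1}$,
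and we find again that $M_f(r)=0$.

Hence $\partial_t^dU=0$ in $\Pi$. For each $r$, the function $t\mapsto U(t,r)$ is a bounded polynomial, so it is constant.
Lemma~\ref{stationary} now gives $U=0$.
\end{proof}

\subsection{Step 3: the general case}

\begin{proof}[Proof of Proposition~\ref{rigidity}]
Suppose that $U$ has the decay property and is not identically zero. After a rescaling \eqref{scaling}, we may assume that $U(0,1)\neq0$. Put
\[
\epsilon=\min\{\epsilon_0,|U(0,1)|\},\qquad \Sigma=\{(t,r)\in\Pi:\ r^a|U(t,r)|\geq\epsilon\}.
\]
For $\delta>0$, the set $\Sigma_\delta=\Sigma\cap\{r-\delta|t|\geq1\}$ is closed in $\R^2$ and contains $(0,1)$. We claim that it is bounded.

If not, it contains points $(t_n,r_n)$ with $r_n\to\infty$. Since $|t_n|/r_n\leq1/\delta$, we may assume that $t_n/r_n\to t_*\in\R$.
By Remark~\ref{basic}(ii), a subsequence of $U^{0,r_n}$ converges to a solution $U_*$ with the decay property, and $|U_*(t_*,1)|\geq\epsilon$.
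On the other hand, Remark~\ref{basic}(i) at $t=0$ shows that $U_*(0,\cdot)=\partial_tU_*(0,\cdot)=0$.
This contradicts Lemma~\ref{zerodata} and proves the claim.

It follows that $r-\delta|t|$ attains its maximum over $\Sigma$ at some point $(t_\delta,r_\delta)$. By the triangle inequality, every $(t,r)\in\Sigma$
satisfies $r\leq r_\delta+\delta|t-t_\delta|$. For $U_\delta=U^{t_\delta,r_\delta}$ we therefore have
\[
|U_\delta(0,1)|\geq\epsilon,\qquad r^a|U_\delta(t,r)|<\epsilon\quad\text{whenever } r>1+\delta|t| .
\]
By Remark~\ref{basic}(ii), $U_\delta$ converges along a sequence $\delta\to0$ to a solution with the decay property.
This limit satisfies \eqref{small} and does not vanish at $(0,1)$, which contradicts Lemma~\ref{cylinder}.
\end{proof}

The proof of Theorem~\ref{main} is now complete.

\begin{Remark}
The sign of the nonlinearity was never used, so Theorem~\ref{main} also holds for the defocusing equation under the assumptions \eqref{range}.
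We did use that the nonlinearity is a polynomial, and we make no claim for other powers.
\end{Remark}

\begin{Remark}
The term involving $\partial_tU$ cannot be dropped from \eqref{D2}. For $p=3$ and $d\geq5$, the self-similar solution
\[
U(t,r)=\frac{\sqrt{8(d-1)(d-4)}\;t}{(d-4)t^2+3r^2}
\]
of \cite{GS21} satisfies \eqref{D1} and $\sup_t\int_0^\infty|rU|^2\,dr/r<\infty$. However, $r^2\partial_tU(0,r)$ is a nonzero constant.
\end{Remark}

\section{Appendix: Two elementary inequalities}

\begin{proof}[Proof of Lemma~\ref{radial}]
For a function $f$ on $\R^d$, not necessarily radial, let $Qf(r)$ be $\chi(r)$ times the mean of $f$ over the sphere of radius $r$.
Differentiation under the integral and the Cauchy--Schwarz inequality show that $Q$ is bounded from $H^n(\R^d)$ to $H^n(\R)$ for every
integer $n\geq0$. By interpolation, it is bounded from $H^\alpha(\R^d)$ to $H^\alpha(\R)$.

Now let $f\in\dot H^\alpha(\R^d)$ be radial, so that $Qf=\chi f$. Write $f=f_1+f_2$, where $\hat f_1=\one_{\{|\xi|\geq1\}}\hat f$.
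We have $\norm{f_1}_{H^\alpha}\les\norm{f}_{\dot H^\alpha}$, which takes care of $Qf_1$. Since $\alpha<d/2$, the Cauchy--Schwarz inequality gives
$\norm{\hat f_2}_{L^1}\leq C(\alpha)\norm{f}_{\dot H^\alpha}$. This bounds every derivative of $f_2$ in $L^\infty$, which takes care of $Qf_2$.
\end{proof}

\begin{Lemma}[Landau--Kolmogorov inequality, \cite{Ko49}]\label{LK}
Let $n\geq1$, and let $h\in C^n(\R)$ be such that $h$ and $h^{(n)}$ are bounded. For $0\leq i\leq n$,
\[
\norm{h^{(i)}}_{L^\infty}\leq C_n\,\norm{h}_{L^\infty}^{1-i/n}\,\norm{h^{(n)}}_{L^\infty}^{i/n}.
\]
\end{Lemma}

\begin{proof}
We may assume that $0<i<n$. Let $t\in\R$ and $\lambda>0$. By Taylor's formula, the polynomial
$y\mapsto\sum_{j<n}h^{(j)}(t)\lambda^jy^j/j!$ is bounded on $[0,1]$ by $\norm{h}_{L^\infty}+\lambda^n\norm{h^{(n)}}_{L^\infty}$.
All norms on the space of polynomials of degree less than $n$ are equivalent, so
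\[
|h^{(i)}(t)|\leq C_n\big(\lambda^{-i}\norm{h}_{L^\infty}+\lambda^{n-i}\norm{h^{(n)}}_{L^\infty}\big).
\]
Taking the infimum over $\lambda$ gives the result.
\end{proof}

\end{document}
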